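\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Herm}{Herm}
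\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The stability manifolds of abelian threefolds and fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the space of numerical stability conditions of every complex abelian threefold, and of every complex abelian fourfold whose algebraic cohomology is generated by divisors. It is the universal cover of the space of positively oriented central charges which vanish on no limit of semihomogeneous classes. Complex multiplication is allowed. The hypothesis in dimension four is also necessary for this description to hold.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

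Bridgeland stability conditions \cite{Bri07} are now known to exist on every smooth complex projective variety \cite{Li26}. Much less is known about which central charges occur. For abelian varieties the answer was found by Bridgeland in dimensions one and two \cite{Bri07,Bri08}, and by Bayer--Macr\`i--Stellari \cite{BMS} and Fu--Li--Zhao \cite{FLZ} for threefolds of Picard rank one. Haiden and Sung \cite{HS} then described a component of $\Stab(E^3)$ for an elliptic curve $E$ without complex multiplication, in agreement with a conjecture of Kontsevich.

Their theorem has three hypotheses: the variety is a power of a curve, it has no complex multiplication, and it has dimension three. We remove the first two, and we find exactly when the description persists in dimension four.

\subsection{Main result}

Let $X$ be a complex abelian variety of dimension $n$, and let $\omega\in\NS(X)_\Q$ be ample. Let $\Lambda$ be the numerical Grothendieck group, embedded in cohomology by the Chern character. We write $\Stab(X)$ for the space of stability conditions on $D^b(X)$ with the support property on all of $\Lambda$. Put
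\[
\cL\coloneqq\overline{\{re^D\mid r\in\R,\ D\in\NS(X)_\R\}}\setminus\{0\}\subset\Lambda_\R .
\]
Let $\cU^+(X)$ be the set of $Z\in\Hom(\Lambda,\C)$ such that
\begin{enumerate}
\item $Z(\lambda)\neq0$ for all $\lambda\in\cL$;
\item all roots of the polynomial $x\mapsto Z(e^{x\omega})$ lie in the upper half-plane.
\end{enumerate}
Since $\cL$ contains the class of a point, (1) implies that this polynomial has degree $n$ and no real root. So (2) selects a union of components of the open set (1), and it does not depend on $\omega$.

We say that $X$ is \emph{of Lefschetz type} if the ring $\Lambda_\Q$ is generated by divisors, or equivalently if $\cL$ spans $\Lambda_\R$. By the hard Lefschetz theorem this is automatic for $n\leq3$.

\begin{theorem}\label{thm:main}
Let $X$ be any complex abelian threefold, or any complex abelian fourfold of Lefschetz type. Then the central charge map is a universal covering
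\[
\Stab(X)\longrightarrow\cU^+(X).
\]
Conversely, if $X$ is an abelian variety of any dimension and every element of $\cU^+(X)$ is the central charge of a stability condition, then $X$ is of Lefschetz type.
\end{theorem}

For example, if $E$ has complex multiplication, the theorem determines $\Stab(E^3)$ and $\Stab(E^4)$, which have dimensions $20$ and $70$. The fourfolds which are not of Lefschetz type are those with exceptional Weil classes \cite{MZ}; these classes are algebraic by Markman's theorem \cite{Mar}. Taking products with elliptic curves, we see that the description fails for some abelian variety in every dimension $n\geq4$.

The theorem yields Bogomolov--Gieseker type inequalities for all stability conditions at once.

\begin{corollary}\label{cor:main}
Let $X$ be as in the first part of Theorem~\ref{thm:main}, and let $F$ be semistable for a stability condition with central charge $Z$. Then $[F]$ lies in the convex cone spanned by the $\lambda\in\cL$ with $Z(\lambda)\in\R_{>0}Z(F)$.
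\end{corollary}

\subsection{Mirror symmetry motivations}

For $X=E^n$ without complex multiplication, the mirror isomorphism of \cite{HS} takes $\cL$ to the cone over the Lagrangian Grassmannian of $\R^{2n}$. It takes $\cU^+(X)$ to Kontsevich's domain $\cU^+(n)$, studied in \cite{Hai}. With complex multiplication there are algebraic classes which are not mirror to Lagrangian cycles. The definition above lets the semihomogeneous bundles take the place of the linear Lagrangians, following the point of view of Polishchuk \cite{Pol14}.

\subsection{Outline of argument}

The idea is to classify imaginary parts of central charges first. They have far fewer moduli than the central charges themselves.

Part~\ref{part:sym} introduces the symmetry group $G$ and its action on stability conditions. It also shows that a stability condition is determined by its central charge up to even shifts.

Part~\ref{part:A} puts $\Im Z$ into normal form under $G$. For threefolds there is a single orbit up to scale. For fourfolds the normal forms fill a convex body, which we compare with the polar of the convex hull of $\mathrm{SO}(6)$.

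Part~\ref{part:B} proves the inequalities which realize these normal forms. The input is the Bogomolov inequality for a $(2,2)$-class which need not be algebraic. We transfer it from slope stable sheaves to Bridgeland semistable objects by working on $X$ and on its dual simultaneously.

Part~\ref{part:proof} passes from imaginary parts to central charges, by means of a uniform support estimate.

\subsection{Relation to other works}

Stability conditions on abelian threefolds were constructed in \cite{MP,BMS}, and full support was proved in \cite{OPT}. The proof in \cite{HS} uses a normal form for the complex central charge and quadratic forms adapted to the product $E^3$. From it we keep the use of a dense group of rational symmetries, which goes back to \cite{Pol14}. We use no product structure. Our only existence input is the theorem of Giovenzana--Robotis--Rota--Zuliani \cite{GRRZ}, which builds on \cite{Li26}.

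The study of stability conditions through their imaginary parts is due to Li \cite{Li25}. Lemma~\ref{lem:convex} is a version of his convexity result, and our use of monotonicity under twisting and of restriction follows \cite{Li25,Li26}. Proposition~\ref{prop:unique} is modelled on the theorem of Li--Macr\`i--Perry--Stellari--Zhao for products of curves \cite{LMPSZ}. Comparing tilted hearts across a Fourier--Mukai transform is the method of Maciocia--Piyaratne \cite{MP}. Bogomolov inequalities for non-algebraic classes of the kind used here appear in Verbitsky's work on hyperk\"ahler manifolds \cite{Ver}.

\subsection{Further directions}

We do not treat varieties of Lefschetz type of dimension at least five. There the normal form has more terms, and Part~\ref{part:B} does not control them. For fourfolds with exceptional Weil classes we show that the central charges form a proper open subset of $\cU^+(X)$, but we do not determine this subset.

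\subsection{Conventions and cited results}

A stability condition is written $\sigma=(Z,\cP)$, and $m_\sigma$ is its mass function. We fix a norm on $\Lambda_\R$. A \emph{support constant} is a number $C$ with $\|[F]\|\leq C|Z(F)|$ for all semistable $F$. A bounded t-structure is \emph{invariant} if it is preserved by translations and by tensoring with $\Pic^0(X)$. We use the following results.

\begin{itemize}
\item[(R1)] \cite{Bri07,Bay} A stability condition deforms over a ball of central charges whose radius depends only on a support constant $C$. Along a path, the extremal phases $\phi^\pm(F)$ and $\log m(F)$ vary with speed at most $C\|\dot Z\|$. If $\Im Z$ is constant, so is the heart $\cP(0,1]$.
\item[(R2)] \cite{Pol07,Pol14,FLZ} Every $\sigma\in\Stab(X)$ is invariant. Simple semihomogeneous bundles are stable, and skyscraper sheaves are stable of a common phase.
\item[(R3)] \cite{Pol14}, \cite[Section 4.1]{HS} Let $V$ be a semihomogeneous bundle. The objects $F$ with $F\otimes V\in\cP(\phi)$ form the slicing of a stability condition.
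\item[(R4)] \cite[Corollary 2.2.2]{Pol07} Let $\psi\colon S\to X$ be finite, with $S$ smooth and projective. Suppose $\psi_*\cO_S\otimes\cP(\phi)\subset\cP(\geq\phi)$ for all $\phi$. Then the objects $F$ with $\psi_*F\in\cP(\phi)$ form the slicing of a stability condition on $S$.
\item[(R5)] \cite[Section 2.2]{LMPSZ} Two stability conditions with the same central charge and with $\cP_2(0,1]\subset\cP_1(-1,2]$ are equal.
\item[(R6)] \cite{GRRZ} If $X$ is of Lefschetz type, then $\Stab(X)\neq\emptyset$.
\end{itemize}

\part{Symmetries}\label{part:sym}

\section{The tube domain}\label{sec:tube}

In this section $X$ is of Lefschetz type. We fix notation and record the topology of $\cU^+(X)$.

\subsection{The group $G$}

The class $\omega$ identifies $H^{1,1}(X,\R)$ with the Hermitian operators on $\C^n$, so that $\omega=1$. Then $J\coloneqq\NS(X)_\R$ is the Jordan algebra of self-adjoint elements of $\End(X)_\R$. Likewise $H^{p,p}(X)=\End(\bigwedge^p\C^n)$ and $e^\tau=(\bigwedge^p\tau)_p$.

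Let $\Phi\colon D^b(X)\to D^b(\hat X)$ be the Fourier--Mukai transform. Identify $\NS(\hat X)_\R$ with $J$ using $\omega$. Then $\Phi(e^\tau)$ is a fixed positive multiple of $\det(\tau)e^{-\tau^{-1}}$. For $D\in J$, we call multiplication by $e^D$ a \emph{twist}, and we call $\Phi^{-1}e^D\Phi$ a \emph{dual twist}. The latter acts by
\begin{equation}\label{eq:dual}
e^\tau\longmapsto\det(1-D\tau)\,e^{\tau(1-D\tau)^{-1}}.
\end{equation}

Let $G\subset\mathrm{GL}(\Lambda_\R)$ be generated by twists and dual twists. It preserves $\cL$ and the Euler form. It permutes the lines $\C e^\tau$ for $\tau$ in the tube domain $\{\tau\in J_\C\mid\Im\tau>0\}$. In this way $G$ maps onto the identity component of the automorphism group of the domain, with kernel contained in $\{\pm1\}$.

Let $K$ be the stabilizer of $\tau=i$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Let $\eta_+,\eta_-\in\mathfrak g$ generate the twists and dual twists by multiples of $\omega$, and put $\xi=\eta_++\eta_-$. We use the following standard facts on tube domains \cite[Chapter X]{FK}; see \cite{GLO,Pol14} for the present setting.
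\begin{itemize}
\item $K$ is compact, commutes with $\xi$, and is transitive on the lines in $\cL$.
\item Every point of the domain is $K$-conjugate to some $iH$ with $0<H\leq1$.
\item $[\mathfrak p,\mathfrak p]=\mathfrak k$. The $K$-conjugates of $\eta_+$ include $\eta_-$ and span $\R\xi\oplus\mathfrak p$.
\end{itemize}

\subsection{Cayley coordinates}

Decompose $v\in\bigoplus H^{p,p}(X)$ as $\sum_{p=0}^nv_p$, where $\xi v_p=i(2p-n)v_p$. Complex conjugation exchanges the components $p$ and $n-p$. The Cayley transform identifies the $p$-th eigenspace with $\End(\bigwedge^p\C^n)$ in such a way that
\begin{equation}\label{eq:cayley}
(e^\tau)_p=\det(1-i\tau)\,{\textstyle\bigwedge^p}U,\qquad U=(1+i\tau)(1-i\tau)^{-1}.
\end{equation}
The $p$-th eigenspace of $\Lambda_\C$ becomes the space of algebraic classes of codimension $p$. The subspace $\mathfrak p_+\subset\mathfrak p_\C$ which raises $p$ acts by multiplication with $J_\C$.

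The number $v_n$ is a constant multiple of
\[
Z_0(v)\coloneqq-\int_Xe^{-i\omega}v .
\]
For $n=4$ the constant is negative. The group $K$ acts on $v_n$ by a unitary character. The elements $\lambda\in\cL$ with $|\lambda_n|=1$ are given by
\begin{equation}\label{eq:lag}
\lambda_p=\pm\det(U)^{-1/2}{\textstyle\bigwedge^p}U,\qquad U\in\exp(iJ).
\end{equation}

\begin{lemma}\label{lem:U}
Let $Z\in\cU^+(X)$.
\begin{enumerate}
\item For $\lambda\in\cL$, the function $\Im Z(e^{t\xi}\lambda)$ has $2n$ simple zeros in $[0,2\pi)$.
\item For nef $H\neq0$, the polynomial $Z(e^{xH})$ is nonconstant and has all its roots in the upper half-plane.
\end{enumerate}
Moreover, evaluation on the class of a point is a homotopy equivalence $\cU^+(X)\to\C^\times$.
\end{lemma}

\begin{proof}
Put $P(z)=\sum_pZ(\lambda_p)z^p$, so that $Z(e^{t\xi}\lambda)=e^{-int}P(e^{2it})$. Then $P$ has no root on the unit circle. For $\lambda=e^0$ it has $n$ roots in the open disc, by the definition of $\cU^+(X)$. By connectedness the same holds for all $\lambda$. So $\arg Z(e^{t\xi}\lambda)$ has positive derivative and winds $n$ times, which gives (1).

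For ample $H$, (2) follows from connectedness of the ample cone. If $H$ is nef of rank $r$, then $H^r\in\cL$. So the polynomial has degree $r$ and no real root, and (2) follows by passing to the limit.

For the last claim we use the retraction of \cite[Proposition 2.5]{Hai}. The charges $Z_s(v)=\sum_ps^{n-p}Z(v_p)$ satisfy $Z_s(\lambda)=s^nP(1/s)\neq0$ for $0\leq s\leq1$. They retract $\cU^+(X)$ onto the nonzero multiples of $v_n$.
\end{proof}

\section{Twisting stability conditions}\label{sec:twist}

In this section and the next, $X$ is an arbitrary abelian variety. For $D\in\NS(X)_\Q$ put $V_D=N_*L$, where $N$ denotes multiplication by a sufficiently divisible integer and $c_1(L)=N^2D$. This is a semihomogeneous bundle of class $N^{2n}e^D$. Let $\sigma^D$ be the stability condition given by (R3), with central charge normalized to $Z\circ e^D$.

We write $\sigma\leq\sigma'$ if $\cP(\geq\phi)\subset\cP'(\geq\phi)$ for all $\phi$.

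\begin{prop}\label{prop:twist}
The map $(\sigma,D)\mapsto\sigma^D$ extends to a continuous action of $\NS(X)_\R$ on $\Stab(X)$. It preserves the order, and $\sigma\leq\sigma^D$ for nef $D$. The same holds for dual twists.
\end{prop}

The first ingredient is Hacon's argument for generic vanishing \cite{Hac}.

\begin{lemma}\label{lem:mono}
Let $\cA$ be the heart of an invariant t-structure, and let $D$ be ample. Then $V_D\otimes\cA^{\leq0}\subset\cA^{\leq0}$ and $V_{-D}\otimes\cA^{\geq0}\subset\cA^{\geq0}$.
\end{lemma}

\begin{proof}
Let $A\in\cA^{\leq0}$ and $B\in\cA^{\geq1}$. The derived fibers of $\Phi(A^\vee\otimes B)$ are the complexes $\RHom(A,B\otimes P)$ with $P\in\Pic^0(X)$. They lie in positive degrees, hence so does $\Phi(A^\vee\otimes B)$. Since $\Phi(V_D)$ is a sheaf,
\[
\Hom(A\otimes V_D,B)=\Hom\bigl(\Phi(V_D),\Phi(A^\vee\otimes B)\bigr)=0.
\]
The second inclusion follows by adjunction.
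\end{proof}

A \emph{size function} is a function $d\geq0$ on objects with the following properties. It is additive on direct sums, subadditive on triangles, and invariant under translations and $\Pic^0(X)$. For each $F$ it vanishes on almost all shifts of $F$.

If a functional $f$ is nonnegative on an invariant heart $\cA$, then $F\mapsto f(H^j_\cA F)$ is a size function. In particular, a stability condition gives size functions
\[
d^\phi(F)=\int_{(\phi,\phi+1]}\sin\pi(t-\phi)\,d\mu_F(t).
\]
Here the measure $\mu_F$ records the phases and masses of the Harder--Narasimhan (HN) factors of $F$.

A \emph{word} $w$ is a finite sequence of twists and dual twists. If its parameters are rational, it defines a functor, and $[wF]=r(w)\,w[F]$, where $r(w)$ is the product of the ranks of the bundles used. The number $d(wF)/r(w)$ does not depend on the choice of these bundles, by invariance. The next lemma is analogous to the continuity of cohomological rank functions \cite{JP}.

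\begin{lemma}\label{lem:lip}
Fix $F$, a size function $d$, and the pattern of twists and dual twists in $w$. Then $d(wF)/r(w)$ is a Lipschitz function of the rational parameters of $w$ on bounded sets.
\end{lemma}

\begin{proof}
Truncate a resolution of the diagonal. This gives line bundles $G_i,G_i'$ such that every $F$ is a summand of an iterated cone of shifts of the objects $\RHom(G_i,F)\otimes G_i'$. Put $|F|=\sum_i\dim\Hom^*(G_i,F)$. For an exact functor $\Psi$ we get
\[
d(\Psi F)\leq|F|\max_{i,j}d(\Psi G_i'[j]),
\]
and the same holds with $|\cdot|$ in place of $d$. Hence $d$ is bounded by a multiple of $|\cdot|$, different choices of $|\cdot|$ are equivalent, and $\Phi^{\pm1}$ are bounded. Twisting the resolution, we may take the $G_i$ as negative as we like.

Let $D,D'$ lie in a bounded set, with $D'-D$ ample. Use the same $N$ for both, and choose an injection $V_D\to V_{D'}$ with cokernel $Q$. For negative enough $G_i$, the complexes $\RHom(G_i,G_j'\otimes V_D)$ and $\RHom(G_i,G_j'\otimes V_{D'})$ lie in degree zero, and the first injects into the second. Riemann--Roch then gives
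\[
|F\otimes V_D|\leq CN^{2n}|F|,\qquad|F\otimes Q|\leq CN^{2n}\|D-D'\|\,|F|.
\]
Two arbitrary nearby classes can both be compared in this way with a third nearby class. The lemma follows by changing one letter of $w$ at a time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
Let $D$ range over the rational points of a ball. The $\sigma^D$ have a common support constant. Fix $F$, and let $\mu_D$ be its HN measure for $\sigma^D$.

Since skyscraper sheaves are stable, the $\sigma$-phases of all sheaves lie in a fixed interval of length $n$. So the $\mu_D$ are supported in a fixed compact interval, and by Lemma~\ref{lem:lip} they have bounded mass. Such a measure is determined by the numbers $d^\phi$. By compactness and Lemma~\ref{lem:lip}, the map $D\mapsto\mu_D$ is therefore uniformly continuous for the weak topology.

The atoms of $\mu_D$ have mass bounded below, by the support property. Hence $\phi^\pm_{\sigma^D}(F)$ is uniformly continuous in $D$. At each $D$ it is an argument of $Z(e^Dv)$, divided by $\pi$, where $v$ lies in a finite set and $|Z(e^Dv)|\geq c\|v\|$. It follows that $\phi^\pm_{\sigma^D}(F)$ is Lipschitz in $D$, with a constant independent of $F$.

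By (R1), $D\mapsto\sigma^D$ now extends to real $D$. For rational $D$, the map $\sigma\mapsto\sigma^D$ preserves the order and does not increase the distance between slicings. These properties and the group law pass to the limit. The inequality $\sigma\leq\sigma^D$ follows from Lemma~\ref{lem:mono}.
\end{proof}

\begin{corollary}\label{cor:image}
The central charge of every $\sigma\in\Stab(X)$ lies in $\cU^+(X)$.
\end{corollary}

\begin{proof}
By (R2) and the support property, $Z$ does not vanish on $\cL$. By Proposition~\ref{prop:twist}, every stability condition satisfies $\Im(Z(\omega v)/Z(v))\geq0$ on its semistable classes $v$.

Deform $\sigma$ along the path $Z_s=Z\circ e^{-is\omega}$, $s\geq0$. The inequality says that $\frac{d}{ds}|Z_s(v)|\geq0$ whenever $v$ is $\sigma_s$-semistable. The mass of a fixed object is locally Lipschitz in $s$, and locally it is given by one of finitely many expressions $\sum_i|Z_s(v^i)|$. So it is nondecreasing. Thus
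\[
\|[F]\|\leq Cm_\sigma(F)\leq Cm_{\sigma_s}(F),
\]
and the deformation exists for all $s\geq0$. Hence $Z(e^{(x-is)\omega})\neq0$ for $x\in\R$ and $s\geq0$.
\end{proof}

\section{Restriction and uniqueness}\label{sec:restrict}

\begin{prop}\label{prop:unique}
An element of $\Stab(X)$ is determined by its central charge and the phase of the skyscraper sheaves.
\end{prop}

We first set up restriction. Fix a very ample line bundle $L$ whose class is a multiple of $\omega$. By Proposition~\ref{prop:twist}, for large $N$ the twists by $-jL/N^2$ with $0\leq j\leq n$ lower phases by less than $1/2$.

Let $S\subset X$ be a smooth complete intersection of members of $|L|$, and let $\psi\colon S\to X$ be the restriction of multiplication by $N$. By the Koszul resolution, $\psi_*\cO_S$ is an iterated extension of copies of the objects $N_*L^{-j}[j]$. So (R4) gives a stability condition on $S$, with slicing $\cP_S$.

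The object $\psi_*(F\otimes L^{-1})$ is a summand of $\psi_*F\otimes N_*L^{-1}$. Hence, for a smooth divisor $Y\subset S$ cut out by $L$,
\begin{equation}\label{eq:restrict}
F\in\cP_S(\phi)\quad\Longrightarrow\quad F|_Y\in\cP_Y[\phi,\phi+1].
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Let $\sigma,\sigma'$ have the same data, and choose $N$ large for both. We show that $\cP_S=\cP'_S$ by induction on $\dim S$. The case of dimension zero is clear.

Let $F\in\cP_S(\geq a)$. Let $F'\to F\to B$ be the triangle in which $B$ is the last HN factor for $\cP'_S$, of phase $b$. Choose $Y$ meeting the support of $B$. By \eqref{eq:restrict} and induction,
\[
F|_Y\in\cP_Y(\geq a),\qquad F'|_Y[1]\in\cP_Y(>b+1),\qquad 0\neq B|_Y\in\cP_Y(\leq b+1).
\]
Hence $a\leq b+1$. By symmetry the two slicings are at distance at most one, and (R5) shows that they agree.

For $S=X$ this gives $\sigma=\sigma'$, because $N_*N^*F$ is a sum of twists of $F$ by elements of $\Pic^0(X)$.
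\end{proof}

\part{A-model: Normal forms}\label{part:A}

\section{Imaginary parts of central charges}\label{sec:normal}

From now on, until the proof of the converse in Section~\ref{sec:cover}, $X$ is of Lefschetz type and $n\in\{3,4\}$.

For $n=4$, the representation $\bigwedge^2\C^4$ of $\mathrm{SU}(4)$ has a real form $\R^6$, on which the group acts as $\mathrm{SO}(6)$. By \eqref{eq:lag}, the components $v_2$ of classes $v\in\Lambda_\R$ form the span of
\[
\cS\coloneqq\{{\textstyle\bigwedge^2}U\mid U\in\exp(iJ),\ \det U=1\}\subset\mathrm{SO}(6).
\]
Note that $\cS=-\cS$ and that $K$ preserves $\cS$. Let $\cS^\circ$ be the polar body of $\cS$, that is, the set of linear functions on this span which are at most $1$ on $\cS$. This section proves the following two statements.

\begin{prop}\label{prop:normal}
Let $Z\in\cU^+(X)$. Up to the action of $G$ and a positive scalar, $\Im Z$ is the functional
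\[
\Re v_3\quad(n=3),\qquad\qquad\Re v_4+A(v_2)\quad(n=4),
\]
where $A$ lies in the interior of $\cS^\circ$.
\end{prop}

For $n=4$, call $q\in H^{2,2}(X,\R)$ \emph{admissible} if $q-\omega^2$ is primitive and $qD^2\leq0$ for all primitive $D\in H^{1,1}(X,\R)$. Neither $q$ nor $D$ is assumed to be algebraic.

\begin{prop}\label{prop:extreme}
Let $n=4$, and let $A$ be an extreme point of $\cS^\circ$ with $A(1)=1$. After conjugating $X$ by a suitable automorphism of $\C$, there are an admissible class $q$ and a number $b>0$ such that
\[
A(v_2)-\Re v_4=b\,q\cdot\ch_2(v)\qquad\text{for all }v\in\Lambda_\R.
\]
\end{prop}

Conjugation does not change $X$ as a scheme. So it changes neither $\Lambda$ nor $\Stab(X)$, but only the embedding of $J$ in the Hermitian operators.

\subsection{The normal form}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Put $f=\Im Z$, and consider the function
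\[
\nu(\tau)=|f(e^\tau)|\det(\Im\tau)^{-1/2}
\]
on the tube domain. Its formation is $G$-equivariant, because $\det\Im\tau$ is a multiple of the Euler pairing of $e^\tau$ and $e^{\bar\tau}$. We claim that $\nu$ is positive and proper.

Write $\tau=k(iH)$ with $k\in K$ and $0<H\leq1$. Write $H=hH_1$, where $h$ is the largest eigenvalue of $H$, and put $p(x)=f(ke^{xH_1})$. By Lemma~\ref{lem:U}(2), the polynomial $p$ is nonzero and has only simple real roots. This is true for all $k\in K$ and all nef $H_1$ of norm one. By compactness, $|p(0)|+|p'(0)|$ is bounded below.

Since the roots are real, $|p(ih)|\geq\max(|p(0)|,h|p'(0)|/n)$. Therefore
\[
\nu(\tau)\geq c\,h\det(H)^{-1/2}\geq c\det(H)^{1/n-1/2}.
\]
As $n\geq3$, the claim follows.

Move a minimum of $\nu$ to $\tau=i$. In the coordinate $U\in J_\C$ of \eqref{eq:cayley}, $\nu$ is proportional to
\[
\Bigl|f\Bigl(\sum_p{\textstyle\bigwedge^p}U\Bigr)\Bigr|\det(1-U^*U)^{-1/2}.
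\]
Its first variation at $U=0$ vanishes. So $f$ vanishes on the eigenspace $p=1$, and by conjugation also on $p=n-1$. It does not vanish on $p=0$. Applying $e^{t\xi}$ and rescaling gives the stated form.

Finally, let $n=4$ and $R\in\cS$. By Lemma~\ref{lem:U}(1), $\cos4t+A(R)$ has eight simple zeros. Hence $|A(R)|<1$.
\end{proof}

\subsection{Extreme points}

\begin{lemma}\label{lem:extend}
After conjugating $X$ if necessary, any given extreme point of $\cS^\circ$ extends to a linear function on $\End(\R^6)$ which is at most $1$ on $\mathrm{SO}(6)$.
\end{lemma}

\begin{proof}
The algebra $\End(X)_\R$ is neither $M_2(\C)$ nor $M_2(\mathbb H)$, by Shimura's classification \cite[Theorem 5]{Shi}. So the pair $(J,\C^4)$ is one of the following.
\begin{itemize}
\item[(a)] $J_1\oplus J_2$ on $\C^2\oplus\C^2$, with $J_i\in\{\R,\R^2,\Sym_2(\R),\Herm_2(\C)\}$.
\item[(b)] $\R$ or $\Sym_2(\R)$, acting diagonally on $\C^2\oplus\C^2$.
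\item[(c)] $J_1\oplus\R$ on $\C^3\oplus\C$, with $J_1\in\{\R,\Sym_3(\R),\Herm_3(\C)\}$.
\item[(d)] $\Sym_4(\R)$.
\item[(e)] $\Herm_4(\C)$.
\end{itemize}
In case (e) we have $\cS=\mathrm{SO}(6)$, and there is nothing to prove. In the other cases, with one exception, we show that $\conv\cS$ is the unit ball of the operator norm on the span of $\cS$. The lemma then follows from the Hahn--Banach theorem.

\emph{Case (a).} Write $U=(e^{i\alpha}x,e^{-i\alpha}y)$. Here $x,y\in\mathrm{SU}(2)$ range over the unit spheres of subspaces $W_1,W_2\subset\mathbb H$ with $\dim W_i=\dim J_i$. On $\R^6=\C\oplus\mathbb H$, the operator $\bigwedge^2U$ is $(z,h)\mapsto(e^{2i\alpha}z,xh\bar y)$. So $\conv\cS$ is the product of a disc and the unit ball of the nuclear norm on $W_1\otimes W_2$.

Take a singular value decomposition $B=\sum s_ix_i\otimes y_i$ with $s_i\geq0$. The operator norm of $B$ on $\mathbb H$ is invariant under $\mathrm{SO}(4)\times\mathrm{SO}(4)$. If there are at most three terms, this group lets us assume $x_i=y_i$. Then $B(1)=\sum s_i$, so the operator norm equals the nuclear norm. This settles case (a) unless $J_1=J_2=\Herm_2(\C)$.

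\emph{Case (b).} Here $\cS$ consists of the elements $\pm(1,x\otimes x)$. Its convex hull is the set of $(\tr B,B)$ with $B\in\Sym^2W_1$ of nuclear norm at most one. Since $\dim W_1\leq3$, the same computation applies.

\emph{Case (c).} Here $\cS$ is $\exp(iJ_1)$, acting on $\R^6=\C^3$. Its convex hull is the unit ball of $J_1\otimes\C$, by the singular value or Takagi decomposition.

\emph{Case (d).} Write $U=gg^T$ with $g\in\mathrm{SU}(4)$. Then $\bigwedge^2U=R\epsilon R^{-1}\epsilon$, where $R=\bigwedge^2g$ and $\epsilon=\mathrm{diag}(1,1,1,-1,-1,-1)$. So $\cS\epsilon$ is the set of orthogonal involutions of trace zero. Its convex hull is the unit ball of the symmetric traceless matrices, because the vertices of $\{t\in[-1,1]^6\mid\sum t_i=0\}$ have entries $\pm1$.

\emph{The exceptional case $J_1=J_2=\Herm_2(\C)$.} An extreme point of $\cS^\circ$ is either a unit functional on the disc, or the functional $x\otimes y\mapsto\langle x,\gamma y\rangle$ with $\gamma\in\mathrm O(\mathbb H)$. The first kind is a matrix coefficient $R\mapsto\langle Re,e'\rangle$ with unit vectors $e,e'$, so it extends as required. The same is true of the second kind if $\det\gamma=1$: for $\gamma y=ayb$ it equals $\langle x\bar b\bar y,a\rangle$.

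Suppose $\det\gamma=-1$. In the present case $X$ is isogenous to the square of an abelian surface whose endomorphism algebra is a commutative CM algebra of degree four. Some automorphism of $\C$ changes exactly one of the two embeddings in its CM type. Indeed, otherwise the reflex field would be quadratic, and the surface would be isogenous to the square of an elliptic curve.

Conjugating $X$ by this automorphism replaces the action of one $J_i$ on $\C^2$ by its transpose. Transposition on $\mathrm{SU}(2)$ is a reflection of $\mathbb H$. So we are reduced to $\det\gamma=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extreme}]
Write the extension given by Lemma~\ref{lem:extend} as $R\mapsto\tr(MR)$. Its maximum on $\mathrm{SO}(6)$ is $1$, attained at the identity. So $M=\frac16+M_0$, with $M_0$ symmetric and traceless.

The symmetric traceless matrices form an irreducible representation of $\mathrm{SU}(4)$. It occurs exactly once in $\bigoplus H^{p,p}(X)$, as the primitive $(2,2)$-classes. Hence $\tr(M_0v_2)$ is the pairing of $\ch_2(v)$ with a real primitive class.

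Expanding \eqref{eq:cayley} for $v=e^\tau$ gives
\[
\tr v_2-6\Re v_4=8\tr{\textstyle\bigwedge^2}\tau,
\]
which is a positive multiple of $\omega^2\ch_2(v)$. So $\tr(Mv_2)-\Re v_4=b\,q\cdot\ch_2(v)$, where $b>0$ and $q-\omega^2$ is primitive.

Let $\tau$ be any Hermitian operator with $\tr\arctan\tau=0$, and put $v=e^\tau$. Then $v_4>0$ and $v_2/v_4\in\mathrm{SO}(6)$, so $q\tau^2\leq0$. Letting $\tau$ tend to zero along this hypersurface shows that $q$ is admissible.
\end{proof}

\part{B-model: A Bogomolov inequality on fourfolds}\label{part:B}

\section{Comparison of t-structures}\label{sec:bog}

In this section $n=4$. We assume given $\sigma_0=(Z_0,\cP)\in\Stab(X)$ for which skyscraper sheaves have phase $1$. Its existence is shown in the proof of Proposition~\ref{prop:im}, without using this section. Our goal is the following.

\begin{prop}\label{prop:bog}
Let $q$ be admissible, let $F$ be $\sigma_0$-semistable, and let $k\in K$. If $v=k[F]$ satisfies $v_4>0$, then $q\cdot\ch_2(v)\leq0$.
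\end{prop}

\begin{corollary}\label{cor:bog}
If $v$ is the class of a $\sigma_0$-semistable object, then $|A(v_2)|\leq|v_4|$ for all $A\in\cS^\circ$.
\end{corollary}

\begin{proof}
We may assume that $A$ is extreme, so that it takes the value $1$ on $\cS$. By transitivity there is $k\in K$ such that $A'=\pm A\circ k^{-1}$ satisfies $A'(1)=1$. Composing $k$ with $e^{t\xi}$, which fixes $v_2$, we may assume that $(kv)_4>0$. Propositions~\ref{prop:extreme} and~\ref{prop:bog} give $A'((kv)_2)\leq|v_4|$. Replacing the object by its shift gives the opposite sign.
\end{proof}

Throughout the section we put
\[
f=q\cdot\ch_2,\qquad\ell=\tfrac16\omega^3\ch_1,\qquad\hat\ell=-\omega\ch_3,\qquad\mu=\frac{\omega^3\ch_1}{\omega^4\rk}.
\]
Thus $\Im Z_0=-\ell-\hat\ell$. Torsion sheaves have slope $+\infty$. Let $\cB$ be the tilt of $\Coh(X)$ generated by the sheaves with $\mu^->0$ and the shifts $F[1]$ of sheaves with $\mu^+\leq0$.

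The phase of $V_{x\omega}$ is continuous in $x$, lies in $[-3,1]$, and is determined modulo $2$ by $Z_0$. It follows that $\cO_X$ has phase $-1$. So $\Phi[2]$ takes $\sigma_0$ to a stability condition of the same kind on $\hat X$, up to a positive scalar.

We use $\Phi[2]$ to transport t-structures from $\hat X$ to $X$, and we mark them with a hat, as in $\widehat\Coh$ and $\hat\cB$. The functional $\hat\ell$ is a positive multiple of the degree on $\hat X$.

\subsection{Slopes and phases}

\begin{lemma}\label{lem:coarse}
We have $\cP(>0)\subset\cB^{\leq0}$ and $\cP(\leq-2)\subset\cB^{\geq1}$. The same holds for $\hat\cB$.
\end{lemma}

\begin{proof}
Take $\psi\colon S\to X$ as in Section~\ref{sec:restrict}, with $S$ a general surface. Skyscraper sheaves on $S$ are stable of phase $1$. Hence $\cP_S(0,1]$ is the tilt of $\Coh(S)$ at a torsion pair, by \cite[Lemma 10.1]{Bri08}, whose proof applies to any smooth projective surface. For a fixed sheaf $E$ on $X$, Grothendieck--Riemann--Roch gives
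\begin{equation}\label{eq:surface}
\Im Z_0(\psi_*\psi^*E)=N^4\omega L^2c_1(E)-N^2\omega L^3\rk(E).
\end{equation}

Let $F\in\cP(>0)$. It has no maps to $\cO_x[-j]$ for $j\geq1$, so $F\in\Coh^{\leq0}$. Also $\psi^*F\in\cP_S(>0)$. So \eqref{eq:surface} is nonnegative for every quotient $E$ of $H^0(F)$. Letting $N\to\infty$ gives $\mu^-(H^0F)\geq0$. The inequality is strict, because a small negative twist of $F$ still lies in $\cP(>0)$.

Let $F\in\cP(\leq-2)$. Then $\Hom(\cO_x,F[j])=0$ for $j\leq2$. For $j=3$ it is nonzero for only finitely many $x$, since $\cO_x[-3]$ is then a stable factor of $F$. So $F$ is locally a complex of vector bundles in degrees $\geq-1$, whose first differential is fiberwise injective outside a finite set. It follows that $F\in\Coh^{\geq0}$ and that $H^0(F)$ is torsion-free.

By \eqref{eq:restrict}, $\psi^*F\in\cP_S(\leq0)$. So \eqref{eq:surface} is nonpositive for every subsheaf $E$ of $H^0(F)$. Hence $\mu^+(H^0F)\leq0$.
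\end{proof}

The next lemma will be applied on $\hat X$.

\begin{lemma}\label{lem:slope}
Let $\cA$ be an invariant heart on a polarized abelian variety, with
\[
\Coh^{\leq-2}\subset\cA^{\leq0}\subset\Coh^{\leq0}.
\]
Let $f$ be a numerical functional which is nonnegative on $\cA$. Suppose that $v\mapsto f(\omega v)$ is a positive multiple of the degree. Then:
\begin{enumerate}
\item $\deg H^{-2}(F)\leq0$ for $F\in\cA^{\geq0}$;
\item $\mu^-(H^0F)\geq0$ for $F\in\cA^{\leq0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking orthogonals gives $\Coh^{\geq0}\subset\cA^{\geq0}\subset\Coh^{\geq-2}$. Put $d_j=f\circ H^j_\cA$.

We first show that $d_2$ vanishes on torsion sheaves $T$, by induction on the dimension of the support. Sheaves lie in $\cA^{\leq2}$, so $d_2$ does not increase on passing to a quotient sheaf. There is a fixed vector bundle $V$ which surjects onto every translate of $T$. For general translates $T_1,\dots,T_r$, the cokernel of $V\to\bigoplus T_i$ has smaller dimension than $T$. Hence $r\,d_2(T)\leq d_2(V)$ for all $r$, and $d_2(T)=0$.

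(1) Let $E=H^{-2}(F)$. The triangle $(\tau^{\geq-1}F)[-1]\to E[2]\to F$ shows that $E[2]\in\cA$. A general section of $L$ gives an exact sequence
\[
0\to E\otimes N_*L^{-1}\to E\otimes N_*\cO\to T\to0,
\]
with $T$ torsion. The first two terms lie in $\cA[-2]$, by Lemma~\ref{lem:mono}. Hence $f(T)=d_2(T)-d_1(T)\leq0$. Letting $N\to\infty$ gives $f(\omega[E])\leq0$.

(2) Suppose first that $E$ is a sheaf which lies in $\cA$. The cokernel of a general injection $E\otimes N_*\cO\to E\otimes N_*L$ is a sheaf in $\cA^{\leq0}$, so it lies in $\cA$. Letting $N\to\infty$ gives $\deg E\geq0$.

Now let $Q$ be a torsion-free sheaf with $\mu^+(Q)<0$. Take the triangle $E\to Q\to Q'$ with $E\in\cA$ and $Q'\in\cA^{\geq1}$. Since $Q'\in\Coh^{\geq-1}$, the object $E$ is a sheaf, and the kernel of $E\to Q$ is $H^{-1}(Q')$. This kernel has nonpositive degree by (1). So the image of $E$ in $Q$ has nonnegative degree, and must be zero.

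Thus $E=0$ and $Q\in\cA^{\geq1}$. An object of $\cA^{\leq0}$ therefore has no nonzero map to such a sheaf $Q$, which proves (2).
\end{proof}

\subsection{The heart attached to $q$}

\begin{lemma}\label{lem:BG}
We have $f\geq0$ on sheaves supported in codimension at least two. If $E$ is torsion-free and $\mu$-semistable, then $f(E)\leq3\mu(E)\ell(E)$.
\end{lemma}

\begin{proof}
The form $qDD'$ on $H^{1,1}(X,\R)$ is positive on $\omega$ and nonpositive on its orthogonal complement. Semipositive forms of rank one are isotropic and pair positively with $\omega$. So any two of them pair nonnegatively. This says that the constant form $q$ is nonnegative on complex $2$-planes, which gives the first claim.

Since $q\omega=\omega^3$, the second claim reads $f(e^{-\mu\omega}[E])\leq0$. By the first claim and the Jordan--H\"older filtration, we may assume that $E$ is stable and reflexive. It then carries an admissible Hermitian--Einstein metric \cite{BS}, whose Chern--Weil currents represent $\ch_1$ and $\ch_2$ \cite{SW}.

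After subtracting $\mu\omega$, the normalized curvature is pointwise $\sum D_a\otimes T_a$. Here the $D_a$ are primitive real $(1,1)$-forms, and the $T_a$ are orthonormal Hermitian endomorphisms. Hence $f(e^{-\mu\omega}[E])=\frac12\int\sum_aqD_a^2\leq0$.
\end{proof}

\begin{lemma}\label{lem:heart}
There is an invariant heart $\cA$ on which $f\geq0$, such that
\[
\cB^{\leq-1}\subset\cA^{\leq0}\subset\cB^{\leq0},\qquad\widehat\Coh{}^{\leq-2}\subset\cA^{\leq0}\subset\widehat\Coh{}^{\leq0}.
\]
\end{lemma}

\begin{proof}
On $\cB$ the function $\ell$ is discrete and nonnegative. By Lemma~\ref{lem:BG}, $\ell=0$ implies $f\geq0$. The heart $\cB$ is noetherian, so the slope $f/\ell$ has HN filtrations; see \cite[Lemma 3.2.4]{BMT}, whose proof does not depend on the dimension.

We obtain a torsion pair in $\cB$. The torsion class $\cT_0$ consists of the objects all of whose quotients have $f\geq0$. The torsion-free class consists of the objects all of whose nonzero subobjects have $f<0$. Let $\cA_0$ be the tilt. It is invariant, and $f\geq0$ on it.

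Let $V$ be a semihomogeneous bundle of class $re^{x\omega}$ with $x>0$. We claim that
\begin{equation}\label{eq:V}
V\in\cT_0,\qquad V^\vee[1]\in\cT_0^\perp.
\end{equation}
A subobject $E\subset V$ in $\cB$ is a torsion-free sheaf with HN slopes in $(0,x]$. So $f(E)\leq3x\ell(E)\leq3x\ell(V)=f(V)$, which gives the first inclusion.

A quotient of $V^\vee[1]$ has the form $E[1]$, where $E$ has HN slopes in $[-x,0]$. So its kernel $E'$ satisfies $f(E')\leq-3x\ell(E')$. Moreover, $V^\vee[1]$ receives no nonzero map from an object of $\cB$ with $\ell=0$. This gives the second inclusion.

Let $\cT\subset\cT_0$ consist of the objects with no nonzero map to $P[1]$ for any $P\in\Pic^0(X)$. It is closed under quotients and extensions, so it is a torsion class in the noetherian category $\cB$. Let $\cA$ be the corresponding tilt.

Objects of $\cA^{\leq0}$ have no maps to $P[j]$ for $j\leq1$. The objects $P[2]$ are the skyscraper sheaves of $\widehat\Coh$. Hence $\cA^{\leq0}\subset\widehat\Coh{}^{\leq0}$.

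The bundles $V$ above lie in $\cT$. They include the negative powers of a polarization on $\hat X$, shifted by $2$. Resolving by these gives $\widehat\Coh{}^{\leq-2}\subset\cA^{\leq0}$.

It remains to show that $f(F)\geq0$ for $F\in\cA$. By Lemma~\ref{lem:mono} and \eqref{eq:V}, we have $V_{x\omega}\otimes\cA_0^{\leq0}\subset\cA^{\leq0}$ for $x>0$. By adjunction, $F\otimes V_{-x\omega}\in\cA_0^{\geq0}$. Letting $x\to0$ in Lemma~\ref{lem:lip} gives $f(H^j_{\cA_0}F)=0$ for $j<0$. Since $F\in\cA_0^{\leq0}$, we conclude that $f(F)\geq0$.
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Proposition~\ref{prop:bog}]
Take $\cA$ from Lemma~\ref{lem:heart}, and put $d_j=f\circ H^j_\cA$.

The primitive class $q-\omega^2$ is orthogonal to the image of $\eta_-$. So \eqref{eq:dual} shows that $f\circ\eta_-$ is a positive multiple of $\hat\ell$. Hence Lemma~\ref{lem:slope} applies to $\cA$ on $\hat X$. We write $\hat H^j$ for cohomology with respect to $\widehat\Coh$.

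\emph{Step 1: $\cA^{\leq0}\subset\cP(\geq-1)$.} Let $E\in\cA^{\leq0}$. By Lemma~\ref{lem:coarse}, $E\in\cB^{\leq0}\subset\cP(>-2)$. Take the triangle
\[
E'\to E\to I,\qquad E'\in\cP(>-1),\quad I\in\cP(-2,-1].
\]
Both $E$ and $E'[1]$ lie in $\cB^{\leq0}$, and $I\in\cB^{\geq0}$. So $I\in\cB$ and $\ell(I)\geq0$.

Both $E$ and $E'[1]$ also lie in $\widehat\Coh{}^{\leq0}$ and have $\mu^-(\hat H^0)\geq0$. For $E$ this is Lemma~\ref{lem:slope}(2), and for $E'[1]$ it is Lemma~\ref{lem:coarse}. So $I$ has the same two properties. Since $I\in\hat\cB^{\geq0}$, we get $\hat\ell(I)\geq0$.

Thus $\Im Z_0(I)\leq0$, which forces $I\in\cP(-1)$.

\emph{Step 2: if $E\in\cP(>0)$, then $d_j(E)=0$ for $j\geq1$.} Since $E\in\cB^{\leq0}$, there is a triangle
\[
E'\to E\to I,\qquad E'\in\cA^{\leq0},\quad I\in\cB\cap\cA[-1].
\]
We must show that $f(I)=0$. By Step 1 and Lemma~\ref{lem:coarse}, $I\in\cP[0,1]$.

For small $t$, the element $e^{t\xi}$ is a word of three letters with small parameters, and it adds $4t/\pi$ to all phases. So there are rational words $w$, with parameters tending to zero, such that $wI\in\cP(>0)\subset\hat\cB^{\leq0}$. By Lemma~\ref{lem:lip}, $\hat\ell(H^j_{\hat\cB}I)=0$ for $j\geq1$. It follows that $\deg\hat H^1(I)=0$ and $\deg\hat H^0(I)\geq0$.

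The only other cohomology sheaf is $\hat H^{-1}(I)$. It has nonpositive degree by Lemma~\ref{lem:slope}(1). Hence $\hat\ell(I)\geq0$.

We also have $\ell(I)\geq0$ and $\Im Z_0(I)\geq0$. Therefore $\ell(I)=0$. As $I\in\cB$, this implies $f(I)\geq0$. As $I\in\cA[-1]$, we get $f(I)=0$.

\emph{Step 3.} Write $k$ as a word. By Proposition~\ref{prop:unique} it acts on $\sigma_0$ by a rotation. After an even shift, $F$ has phase $-1$ for the rotated stability condition.

Approximate the words $e^{\pm t\xi}k$ by rational ones and let $t\to0^+$. This gives two sequences of rational words $w_i^\pm$ with the same limit, such that
\[
w_i^+F\in\cP(>-1),\qquad w_i^-F\in\cP(<-1).
\]
By Step 2, $d_j(w_i^+F)=0$ for $j\geq2$. By Step 1, $w_i^-F\in\cA^{\geq1}$, so $d_j(w_i^-F)=0$ for $j\leq0$.

By Lemma~\ref{lem:lip}, the numbers $d_j(w_i^\pm F)/r(w_i^\pm)$ have a common limit $\delta_j\geq0$. It vanishes for $j\neq1$. Hence $f(v)=-\delta_1\leq0$.
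\end{proof}

\part{Proof of the main theorem}\label{part:proof}

\section{Realizing the imaginary parts}

The goal of this section is the following.

\begin{prop}\label{prop:im}
Let $Z\in\cU^+(X)$ and $f=\Im Z$. Then
\[
Z_f\coloneqq f\circ\xi+if
\]
is the central charge of a stability condition. If $Z$ is the central charge of $\sigma=(Z,\cP)$, this stability condition can be chosen with heart $\cP(0,1]$.
\end{prop}

For $\sigma\in\Stab(X)$, let $\cK(\sigma)\subset\Lambda_\R$ be the closed convex cone spanned by all limits of $[F_i]/\|[F_i]\|$, where the $F_i$ are semistable with phases tending to $1$. By the support property, $Z$ is real and negative on $\cK(\sigma)\setminus\{0\}$.

\begin{lemma}\label{lem:convex}
Let $f=\Im Z$, and let $u$ be a real functional which is negative on $\cK(\sigma)\setminus\{0\}$. Then $u+if$ is the central charge of a stability condition with the same heart as $\sigma$.
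\end{lemma}

\begin{proof}
Let $u_s$ run through the segment from $\Re Z$ to $u$. By compactness there are $c,C>0$, independent of $s$, such that
\[
u_s\leq-c\,m_\sigma+Cf\ \text{ on }\cP(\tfrac12,1],\qquad u_s\geq c\,m_\sigma-Cf\ \text{ on }\cP(0,\tfrac12].
\]
Suppose that $\sigma$ has been deformed to $\sigma_s$, with central charge $Z_s=u_s+if$ and the same heart. Let $F$ be a $\sigma_s$-semistable object of this heart. Take $0\to F'\to F\to F''\to0$ with $F'\in\cP(\frac12,1]$ and $F''\in\cP(0,\frac12]$.

If $u_s(F)\geq0$, then $u_s(F')\geq0$ by semistability. If $u_s(F)\leq0$, then $u_s(F'')\leq0$. In both cases $u_s(F'')-u_s(F')\leq|u_s(F)|$. Hence
\[
c\,m_\sigma(F)\leq|u_s(F)|+Cf(F).
\]
So the $\sigma_s$ have a common support constant, and the whole segment lifts by (R1).
\end{proof}

\begin{lemma}\label{lem:strict}
For $\sigma\in\Stab(X)$ and $f=\Im Z$, the functional $f\circ\xi$ is negative on $\cK(\sigma)\setminus\{0\}$.
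\end{lemma}

\begin{proof}
Let $\cN\subset\mathfrak g$ be the $G$-conjugacy class of $\eta_+$. It spans $\mathfrak g$. By Proposition~\ref{prop:twist}, each $\eta\in\cN$ generates a flow on $\Stab(X)$ which is increasing for the order. So for $v\in\cK(\sigma)$ and $\eta,\eta'\in\cN$, the function
\[
(s,t)\longmapsto f(e^{s\eta}e^{t\eta'}v)
\]
is nonpositive for small $s,t\geq0$ and nonnegative for small $s,t\leq0$. In particular $f(\eta v)\leq0$, and so $f(\xi v)\leq0$. If the linear terms of this function vanish, then its quadratic terms vanish too.

Suppose that $f(\xi v)=0$. Since $\xi=k\eta_+k^{-1}+k\eta_-k^{-1}$ for $k\in K$, we have $f(\eta v)=0$ for every $K$-conjugate $\eta$ of $\eta_+$. Hence $f(\eta v)=f(\eta\eta'v)=0$ for all $\eta,\eta'\in\mathfrak p$. Taking commutators gives $f(\mathfrak gv)=0$. Repeating the argument for $\cN$, we obtain
\[
f(v)=f(\eta v)=f(\eta\eta'v)=0\qquad\text{for all }\eta,\eta'\in\mathfrak g_\C.
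\]

We show that these equations force $v=0$. They are $G$-invariant. So by Corollary~\ref{cor:image} we may assume that $f$ has the form given in Proposition~\ref{prop:normal}.

The equations $f(\xi v)=f(\xi^2v)=0$ give $v_0=v_n=0$. Next, $f(\xi\eta v)=0$ for $\eta\in\mathfrak p_+$ gives $\mathfrak p_+v_{n-1}=0$. Hence $v_{n-1}=0$, and $v_1=0$ by conjugation.

If $n=4$, then $f(\eta\eta'v)=0$ for $\eta,\eta'\in\mathfrak p_+$ says that $v_2$ is orthogonal to all products of two divisors. Since $X$ is of Lefschetz type, $v_2=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:im}]
The second statement follows from Lemmas~\ref{lem:convex} and~\ref{lem:strict}.

Let $\mathcal R$ be the set of imaginary parts of central charges of stability conditions. It is invariant under $G$ and $\R^\times$. By rotation it also contains the real parts. It remains to show that $\mathcal R$ contains all the normal forms of Proposition~\ref{prop:normal}.

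By (R6) and Corollary~\ref{cor:image}, it contains one of them, say $f$. Then it contains $\Re Z_f=f\circ\xi=-n\Im v_n$. Applying $e^{t\xi}$ shows that $\Im Z_0\in\mathcal R$. For $n=3$ we are done.

Let $n=4$. For $f=\Im Z_0$ we have $Z_f=4\Re Z_0+i\Im Z_0$. Rescaling the real part and shifting, we obtain the stability condition $\sigma_0$ of Section~\ref{sec:bog}.

On $\cK(\sigma_0)\setminus\{0\}$ we have $v_4>0$. By Corollary~\ref{cor:bog}, the functional $\Re v_4+A(v_2)$ is positive there for every $A$ in the interior of $\cS^\circ$. By Lemma~\ref{lem:convex} it lies in $\mathcal R$.
\end{proof}

\section{The covering}\label{sec:cover}

\subsection{A uniform support constant}

\begin{prop}\label{prop:uniform}
Let $B\subset\cU^+(X)$ be compact. The stability conditions with central charge in $B$ have a common support constant.
\end{prop}

\begin{proof}
For $Z\in B$ and $\theta\in\R$ put $f_\theta=\Im(e^{-i\pi\theta}Z)$. The charges $Z_{f_\theta}$ form a compact set. By Propositions~\ref{prop:im} and~\ref{prop:unique}, each of them is the central charge of a stability condition which is unique up to even shifts. By (R1) these stability conditions have a common support constant. All constants below depend only on $B$.

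Let $\sigma=(Z,\cP)$ with $Z\in B$. Let $\tau_\theta$ be the stability condition with central charge $Z_{f_\theta}$ and heart $\cP(\theta,\theta+1]$.

If skyscraper sheaves have $\sigma$-phase $\phi_0$, their $\tau_\theta$-phase lies in the same interval $(j,j+1]$, $j\in\mathbb Z$, as $\phi_0-\theta$. So this phase is continuous in $\theta$, and hence so is $\tau_\theta$. By (R1) there is $\delta>0$ with the following property. If $|\theta-\theta'|\leq\delta$, then the slicings of $\tau_\theta$ and $\tau_{\theta'}$ are at distance less than $1/4$, and their masses differ by a factor of at most $2$.

Let $F\in\cP(\phi)$. For $\theta\in[\phi-1,\phi]$, the $\tau_\theta$-phases of $F$ lie in $[0,1]$. Let $a(\theta)$ be the total mass of its HN factors of $\tau_\theta$-phase greater than $1/2$. The object $F$ is semistable of phase $0$ for $\tau_\phi$, and of phase $1$ for $\tau_{\phi-1}$. Thus
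\[
a(\phi)=0,\qquad a(\phi-1)\geq c\,\|[F]\|.
\]

Take the triangle $T\to F\to Q$ which separates the $\tau_\theta$-phases greater than $1/4$ from the rest. Then
\[
m_{\tau_\theta}(T)\leq a(\theta)+\sqrt2\,f_\theta(F).
\]
Let $\theta'\in[\phi-1,\phi]$ be within $\delta$ of $\theta$, and let $d$ be the size function $d^{1/2}$ of $\tau_{\theta'}$. Since $d(Q)=0$, we have $d(F)\leq d(T)\leq2m_{\tau_\theta}(T)$. Also $a(\theta')\leq d(F)+f_{\theta'}(F)$. Therefore
\[
a(\theta')\leq2a(\theta)+4|Z(F)|.
\]
Iterating $\lceil1/\delta\rceil$ times gives $\|[F]\|\leq C|Z(F)|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For any abelian variety, let $\Sigma$ be the set of central charges of elements of $\Stab(X)$. It is an open subset of $\cU^+(X)$, by Corollary~\ref{cor:image}. By Proposition~\ref{prop:unique} and the action of even shifts, $\Stab(X)$ is homeomorphic to
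\[
\{(Z,\phi)\in\Sigma\times\R\mid Z(\cO_x)\in\R_{>0}e^{i\pi\phi}\}.
\]
In particular it is a covering space of $\Sigma$.

Let $X$ be of Lefschetz type and of dimension three or four. Then $\Sigma$ is nonempty by (R6). It is closed in $\cU^+(X)$ by Proposition~\ref{prop:uniform} and (R1). By Lemma~\ref{lem:U}, $\Sigma=\cU^+(X)$ and the covering is universal.

For the converse, let $X$ be arbitrary, with $\Sigma=\cU^+(X)$. This set contains $Z_0$, so it is nonempty. Let $u$ be a real functional which vanishes on $\cL$. Fix a stability condition, and let $F$ be a semistable object. Rotate the stability condition so that $F$ has phase $1$, and call the central charge $Z$.

The line $Z+su$, $s\in\R$, lies in $\cU^+(X)$. So it lifts to $\Stab(X)$, with constant heart. Hence $Z(F)+su(F)<0$ for all $s$, and $u(F)=0$. Semistable classes span $\Lambda$, so $u=0$. Thus $\cL$ spans $\Lambda_\R$.
\end{proof}

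\begin{proof}[Proof of Corollary~\ref{cor:main}]
Rotate so that $F$ has phase $1$. The set $\cL_1=\{\lambda\in\cL\mid Z(\lambda)=-1\}$ is compact. Let $u$ be a real functional which is negative on $\cL_1$.

No charge on the segment from $Z$ to $u+i\Im Z$ vanishes on an element of $\cL$. So the segment lies in $\cU^+(X)$, and it lifts with constant heart. Hence $u(F)<0$. By the separation theorem, $[F]$ lies in the convex cone spanned by $\cL_1$.
\end{proof}

\end{document}
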